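\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Th}{\Theta}
\newcommand{\oo}{\,\bar\otimes\,}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}

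\begin{document}

\title{Bass--Serre Tree Rigidity for Group von Neumann Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G=\G_1*_\Sigma\G_2$, where $\Sigma$ is icc and has trivial one-sided commensurator in both factors. We prove that every group $\La$ with $L(\La)\cong L(\G)$ has a matching amalgam decomposition in two situations: when $\G_1,\G_2$ have property (T), with no further condition on $\Sigma$, and when $\Sigma$ is amenable and each $\G_i$ is an arbitrary product of two non-amenable groups. Chifan and Ioana had proved this for products of bi-exact groups. A version for graphs of groups holds without any icc assumption. We also show that neither hypothesis on $\Sigma$ can be deleted, and that the statement is false for plain free products. The main tool is a criterion for a subalgebra of $L(\La)$ to come from a subgroup of $\La$.
\end{abstract}

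\maketitle

\section{Introduction}

The von Neumann algebra $L(\G)$ of a countable group $\G$ is generated by the left regular representation \cite{MvN43}. It may say very little about $\G$: all icc amenable groups give the same II$_1$ factor \cite{Co76}. Popa's deformation/rigidity theory has revealed the opposite behavior for many non-amenable groups. There are groups that are determined by their von Neumann algebras \cite{IPV10,CIOS21}, and there are direct product decompositions that pass to every group with the same algebra \cite{CdSS15}.

For amalgamated free products, the Bass--Serre rigidity theorems of \cite{IPP05,CH08} compare two given decompositions of a factor. Chifan and Ioana \cite{CI17} were the first to produce a decomposition of an \emph{arbitrary} group $\La$ with $L(\La)=L(\G_1*_\Sigma\G_2)$. They assume that $\Sigma$ is icc and amenable with trivial one-sided commensurator, and that each $\G_i$ is a product of two icc non-amenable bi-exact groups. Later work has treated other particular vertex groups. Iterated amalgams and HNN extensions of products of certain wreath products appear in \cite{CDAD20}, and amalgams of products of relatively solid groups in \cite{CD26}, in both cases over amenable subgroups. Amalgams of property (T) wreath-like products over almost malnormal subgroups with the Haagerup property appear in \cite{AMCFQ26}. See also \cite{CDAD21,CDD23}. Each of these results uses a negative curvature or wreath product structure inside the vertex groups.

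We show that no such structure is needed. For property (T) vertex groups, we also remove all analytic conditions on $\Sigma$.

\begin{main}\label{A}
Let $\G=\G_1*_\Sigma\G_2$, with $\Sigma\neq\G_1,\G_2$. Suppose that for each $i\in\{1,2\}$:
\begin{enumerate}
\item $\Sigma$ is icc, and $[\Sigma:\Sigma\cap g\Sigma g^{-1}]=\infty$ for all $g\in\G_i\setminus\Sigma$;
\item either $\G_i$ has property (T), or $\Sigma$ is amenable and $\G_i$ is a direct product of two non-amenable groups.
\end{enumerate}
If $M=L(\G)=L(\La)$ for a group $\La$, then $\La=\La_1*_\Om\La_2$, and there is a unitary $u\in M$ with
$$uL(\La_1)u^*=L(\G_1),\qquad uL(\La_2)u^*=L(\G_2),\qquad uL(\Om)u^*=L(\Sigma).$$
\end{main}

Condition (2) can be relaxed. Let $\G$ act on a tree without inversions. We call a vertex stabilizer $\G_x$ \emph{rigid} if one of the following holds.
\begin{enumerate}
\item[(R1)] $\G_x$ has property (T).
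\item[(R2)] All edge stabilizers are amenable, and there is $H<\G_x$ such that $H\cap gHg^{-1}$ is non-amenable for all $g\in\G_x$, and either $H<\G$ has relative property (T) or the centralizer $C_\G(H)$ is non-amenable.
\end{enumerate}
We prove Theorem \ref{A} whenever (1) holds and $\G_1,\G_2$ are rigid for the Bass--Serre tree.

\begin{example}
Theorem \ref{A} applies in the following cases.
\begin{enumerate}
\item[(a)] $\G_i=(S*G_i)\times(S'*H_i)$ and $\Sigma=S\times S'$. Here $S,S'$ are icc amenable, and $G_i,H_i$ are any non-trivial groups, exact or not.
\item[(b)] $\G_1=\G_2=SL_n(\Z)$ with $n\geq3$ odd, and $\Sigma\cong\Z^{n-1}\rtimes GL_{n-1}(\Z)$ is the stabilizer of a line in $\mathbb Q^n$. Every other line has an infinite $\Sigma$-orbit. For $n\geq5$, $\Sigma$ itself has property (T). Amalgams of this kind were studied in measure equivalence by Kida \cite{Ki09}.
\end{enumerate}
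\end{example}

To go beyond icc amalgams, suppose that $M=L(\G)=L(\La)$. For a $\G$-set $X$ and a $\La$-set $Y$, write $X\sim Y$ if there is a trace preserving isomorphism $\ell^\infty(X)\rtimes\G\cong\ell^\infty(Y)\rtimes\La$ which is the identity on $M$. The traces come from the counting measures. Informally, the algebras of the stabilizers agree up to cutting into corners and regrouping; see Remark \ref{corners}.

\begin{main}\label{B}
Let $\G$ act without inversions on a countable tree $(V,E)$, with rigid vertex stabilizers, and let $L(\G)=L(\La)$.
\begin{enumerate}
\item If the orbit $\G_x x'$ is infinite for all distinct $x,x'\in V$, then $V\sim Y$ for some $\La$-set $Y$.
\item If all vertices have degree at least two and $\G_ee'$ is infinite for all distinct $e,e'\in E$, then $\La$ acts, possibly with inversions, on a tree $(Y,Z)$ such that $V\sim Y$ and $E\sim Z$.
\end{enumerate}
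\end{main}

For instance, part (2) covers amalgams of torsion-free hyperbolic property (T) groups over maximal cyclic subgroups. Part (1) gives information with no commensurator condition. The dichotomy below was obtained in \cite[Theorem 3.2]{CI17} for products of bi-exact groups and amenable $\Sigma$.

\begin{mcor}\label{C}
Let $\G=\G_1*_\Sigma\G_2$, where each $\G_i$ is icc and rigid and $[\G_i:\Sigma]=\infty$. If $M=L(\G)=L(\La)$, then one of the following holds.
\begin{enumerate}
\item Each $L(\G_i)$ is unitarily conjugate to the algebra of a subgroup of $\La$.
\item There are $\Th<\La$ and non-zero central projections $r_1,r_2\in L(\Th)$ with $r_1+r_2=1$ such that $L(\Th)r_i$ is unitarily conjugate to a corner of $L(\G_i)$.
\end{enumerate}
If $\La$ is torsion-free, then (1) holds. If in addition $L(\Sigma)'\cap M=\C$, then the conclusion of Theorem \ref{A} holds.
\end{mcor}

Call $G$ \emph{W$^*$-superrigid} if, whenever $L(G)=L(H)$, a unitary conjugates $\mathbb TH$ onto $\mathbb TG$. Not all icc property (T) groups are W$^*$-superrigid \cite{Zh26}, and Theorem \ref{A} does not ask for this. But when the vertex groups have the property, the amalgam inherits it.

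\begin{mcor}\label{D}
In the setting of Theorem \ref{A}, if $\G_1$ and $\G_2$ are W$^*$-superrigid, then so is $\G$.
\end{mcor}

By \cite[Theorem 1.3]{CIOS21}, this applies to the property (T) wreath-like products considered there. It recovers the superrigidity theorem of \cite{AMCFQ26}, without amplifications, and allows $\Sigma$ to be far from malnormal. For example, let $G$ be a property (T) regular wreath-like product of a non-trivial abelian group by an icc hyperbolic group $B$. Let $\Sigma<G$ be the preimage of an infinite almost malnormal proper subgroup of $B$. Then $G*_\Sigma G$ is W$^*$-superrigid.

One would like to delete condition (1) from Theorem \ref{A}. The case $\Sigma=\{1\}$ is left open in \cite{CI17}. It turns out that neither half of (1) can be deleted.

\begin{main}\label{E}
\begin{enumerate}
\item Let $\La=(\F_5\times\F_2\times\Z/2)*\Z^2$. Then $$L\big((\F_2\times\F_2)*(\F_2\times\F_2)\big)\cong L(\La),$$ although $\La$ is not a free product of two non-amenable groups.
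\item The conclusion of Theorem \ref{A} can fail when each $\G_i$ is a product of two icc non-amenable groups and $\Sigma$ is icc and amenable.
\item It can also fail for such $\G_i$ when $\Sigma$ is amenable, has trivial one-sided commensurator in both factors, and is not icc.
\end{enumerate}
\end{main}

\begin{remark}
As noted in \cite{CI17}, isomorphism of the free group factors would give $L(\G_1*\G_2)\cong L(\G_1*\G_2*\F_\infty)$ for icc groups $\G_i$, by \cite{DR01}. Such an isomorphism has been announced in \cite{OAI26}. Theorem \ref{E} does not depend on it, and shows in addition that alternative (2) of Corollary \ref{C} occurs. We have not been able to decide whether the last assertion of Corollary \ref{C} holds for groups $\La$ with torsion.
\end{remark}

\subsection*{Comments on the proofs}
As in \cite{PV09,IPV10}, we use the comultiplication $\triangle:M\to M\oo M$, $\triangle(v_h)=v_h\otimes v_h$, associated with $\La$. In \cite{CI17}, subgroups of $\La$ are found through their centralizers, by the ultrapower technique of \cite{Io11}. This is why the internal structure of $\G_i$ matters there. We replace that step by a general criterion, whose simplest case is the following.

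\begin{main}\label{F}
Let $P\subset M=L(\La)$ be a II$_1$ subfactor. Assume that every $P$-$P$-subbimodule of $L^2(M)$ of finite right dimension lies in $L^2(P)$. Then $P$ is unitarily conjugate to the algebra of a subgroup of $\La$ if and only if $\triangle(P)q\prec M\oo P$ for every non-zero projection $q\in\triangle(P)'\cap M\oo M$.
\end{main}

We identify $L^2(M\oo M)$ with the Hilbert--Schmidt operators on $\ell^2(\La)$. The intertwiners from $\triangle(P)$ to $M\oo P$ then form a $*$-algebra of compact operators. Its commutant is atomic abelian and normalized by $\La$, and the required subgroup is the stabilizer of an atom. This is in the spirit of Landstad duality \cite{La79}. The criterion is proved in Section \ref{crit}, and in Section \ref{ident} it is applied first to the vertex algebras and then to the edge algebras. The remaining sections derive the results stated above.

\section{Preliminaries}

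\subsection{Terminology}
Groups are countable, and icc groups are infinite. The canonical unitaries of $L(\G)$ and $L(\La)$ are $u_g$ and $v_h$. For $K<G$, the \emph{virtual centralizer} $vC_G(K)$ consists of the elements with finite $K$-conjugacy class. It is trivial exactly when $L(K)'\cap L(G)=\C$.

If $K$ is torsion-free, then the center of $L(K)$ is trivial or diffuse. Indeed, a non-trivial finite conjugacy class generates a finitely generated torsion-free group with finite conjugacy classes, hence a copy of $\Z^n$. The group $K$ acts on $L(\Z^n)$ through a finite group, and the fixed point algebra is diffuse and central in $L(K)$.

\subsection{Popa's intertwining technique}
Let $A,Q$ be unital subalgebras of a tracial von Neumann algebra $(M,\tau)$. Let $\Pi(A,Q)$ be the supremum of the finite trace projections in $A'\cap\langle M,e_Q\rangle$. It is central in that algebra, and dominates the support of each of its positive elements of finite trace. By \cite[Theorem 2.1]{Po03}, for a projection $q\in A'\cap M$ we have $Aq\prec Q$ if and only if $q\,\Pi(A,Q)\neq0$. We also use that $A\prec Q$ implies $Q'\cap M\prec A'\cap M$ \cite[Lemma 3.5]{Va07}.

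An \emph{intertwining row} from $A$ to $Q$ is a row $\xi=(\xi_1,\dots,\xi_d)$ over $M$ such that $a\xi=\xi\theta(a)$ for all $a\in A$, for some $*$-homomorphism $\theta:A\to\mathbb M_d(Q)$, not necessarily unital. The following is part of Popa's argument.

\begin{lem}\label{rows}
The range of $\Pi(A,Q)$ is the closed linear span of the entries of intertwining rows.
\end{lem}

\begin{proof}
For such a row, $\sum_a\xi_ae_Q\xi_a^*$ commutes with $A$ and has finite trace. This gives one inclusion. Conversely, consider an $A$-$Q$-subbimodule of finite right dimension. After cutting by central projections of $Q$ close to $1$, it is finitely generated over $Q$, by the entries of a row $\xi$ over $L^2(M)$ with $a\xi=\xi\theta(a)$. Since $\xi\xi^*$ commutes with $A$, multiplying $\xi$ on the left by spectral projections of $\xi\xi^*$ gives bounded rows converging to $\xi$. Finally, intertwining rows are stable under right multiplication by unitaries of $Q$.
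\end{proof}

\subsection{Crossed products of $G$-sets}\label{sets}
Let $X$ be a countable $G$-set and $M=L(G)$. Put $N(X)=\ell^\infty(X)\rtimes G$ and $H(X)=L^2(N(X),\Tr)$. The vectors $\delta_xu_g$ form an orthonormal basis of $H(X)$. We use three elementary facts.

\smallskip
(a) $N(X)$ is the direct sum of the basic constructions $\langle M,e_{L(G_x)}\rangle$, with $x$ running over orbit representatives and $\delta_x$ as Jones projection. In particular, $\{\delta_x\}'\cap M=L(G_x)$. For $A\subset M$ and a projection $q\in A'\cap M$, the space $qH(X)$ contains a non-zero $A$-central vector if and only if $Aq\prec L(G_x)$ for some $x\in X$.

(b) For $K<G$, let $X_K$ be the set of points with finite $K$-orbit. Every $L(K)$-central vector of $H(X)$ lies in the closed span of the $\delta_xu_g$ with $x\in X_K$ and $g\in vC_G(K)$. Hence $1_{X_K}$ is the supremum of the finite trace projections in $L(K)'\cap N(X)$. If $vC_G(K)$ is trivial, then every projection of trace one in $L(K)'\cap N(X)$ is some $\delta_x$.

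(c) Let $p\in N(X)$ be a projection with $\Tr(mp)=n\tau(m)$ for all $m\in M$. Write $\delta_xp=\delta_xa_x$ with $a_x\in L^2(M)$. Then $\sum_x\|a_xm\|_2^2=n\|m\|_2^2$. So $a_x\in M$, $\sum_xa_x^*a_x=n$, and $p=\sum_x\delta_xa_x=\sum_xa_x^*\delta_xa_x$.

\begin{lem}\label{transfer}
Let $\mathcal N\supset M$ be a von Neumann algebra, and let $(a_x)_{x\in X}$ be a bounded family in $\mathcal N$ with $u_ga_xu_g^*=a_{gx}$. Then
$$\sum_nb_n^*\delta_{x_n}c_n\longmapsto\sum_nb_n^*a_{x_n}c_n$$
is a well defined $M$-bimodular linear map on the space of all such sums in which $b_n,c_n\in M$ and $\sum b_n^*b_n$, $\sum c_n^*c_n$ are bounded.
\end{lem}

\begin{proof}
Suppose that the sum on the left vanishes. Treating the orbits separately and absorbing group elements, we may assume that $x_n=x$ for all $n$. Let $b,c$ be the columns $(b_n),(c_n)$, and let $\mathbb E=E_{L(G_x)}\otimes\id$. From $b^*(\delta_x\otimes1)c=0$ we get $\mathbb E(bb^*)\mathbb E(cc^*)=0$. So the support $s$ of $\mathbb E(cc^*)$ satisfies $sc=c$ and $sb=0$. As $a_x$ commutes with $L(G_x)$, we obtain $b^*(a_x\otimes1)c=b^*s(a_x\otimes1)c=0$.
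\end{proof}

\section{Identification of Subgroups via the Comultiplication}\label{crit}

In this section $M=L(\La)$. The minimal projections of $\ell^\infty(Y)$, for a $\La$-set $Y$, will be denoted by $d_y$.

\begin{theorem}\label{criterion}
Let $(P_i)_{i\in I}$ be a countable family of unital von Neumann subalgebras of $M$, with Jones projections $e_i$, and put $N=\bigoplus_i\langle M,e_i\rangle$. Assume that
\begin{equation}\label{sep}
\Pi(P_i,P_i)=e_i\quad\text{and}\quad\Pi(P_i,P_j)=0\ \text{ for }i\neq j.
\end{equation}
Then the following are equivalent.
\begin{enumerate}
\item For each $i$ and each non-zero projection $q\in\triangle(P_i)'\cap M\oo M$, there is $j$ such that $\triangle(P_i)q\prec M\oo P_j$.
\item There are a $\La$-set $Y$ and a trace preserving isomorphism $N\cong\ell^\infty(Y)\rtimes\La$ which is the identity on $M$.
\end{enumerate}
Moreover, the isomorphism can be chosen so that each $d_y$ has the form
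\begin{equation}\label{form}
d_y=\sum_nw_n^*e_{i_n}w_n,
\end{equation}
where the $w_n\in M$ are partial isometries with $\sum_nw_n^*w_n=1$ and $q_n:=w_nw_n^*\in P_{i_n}$.
\end{theorem}

\begin{remark}\label{corners}
Since $L(\La_y)=\{d_y\}'\cap M$ and $w_nd_y=e_{i_n}w_n$, formula \eqref{form} gives
\begin{equation}\label{corner}
w_n^*P_{i_n}w_n\subset L(\La_y),\qquad
w_nL(\La_y)w_l^*\subset\begin{cases}P_{i_n}&\text{if }i_n=i_l,\\ \{0\}&\text{otherwise.}\end{cases}
\end{equation}
If the $P_i$ are II$_1$ factors, we can make the $q_n$ with the same index $i_n$ orthogonal and add up the corresponding $w_n$. Then each index occurs at most once, and $L(\La_y)=\bigoplus_nw_n^*P_{i_n}w_n$. If $I$ is a singleton, there is just one $w_n$, and it is unitary. Thus Theorem \ref{F} follows from Theorem \ref{criterion}.
\end{remark}

\subsection*{Proof of Theorem \ref{criterion}}
Assume (2). Then $\triangle$ extends to the trace preserving normal embedding $\triangle_N:N\to M\oo N$ given by $\triangle_N(d_yv_h)=v_h\otimes d_yv_h$. For $n\in N$ of finite trace, $(\tau\otimes\Tr)((v_g\otimes v_h)\triangle_N(n))$ equals $\Tr(v_hn)$ if $g=h$, and $0$ otherwise. Hence
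\begin{equation}\label{dual}
(\tau\otimes\Tr)(a\triangle_N(e_i))=(\tau\otimes\tau)(a)\quad\text{for all }a\in M\oo M.
\end{equation}
So $\triangle_N(e_i)$ is a finite trace projection commuting with $\triangle(P_i)$, and no non-zero $q$ annihilates it. This proves (1).

Now assume (1). Let $H=\ell^2(\La)=L^2(M)$, let $r_g$ be right multiplication by $v_g$, and let $\cS$ be the space of Hilbert--Schmidt operators on $H$. Define a unitary $\xi\mapsto T_\xi$ from $L^2(M\oo M)$ onto $\cS$ by sending $v_a\otimes v_b$ to the matrix unit that maps $v_{b^{-1}a}$ to $v_a$. A check on basis vectors gives, for $x,y\in M$ and $g\in\La$,
\begin{equation}\label{dict}
T_{\triangle(x)\xi(1\otimes y)}=xT_\xi y,\qquad T_{\xi(v_g\otimes1)}=r_gT_\xi r_g^*.
\end{equation}
Similarly, with $\Phi=(\triangle^{-1}\circ E_{\triangle(M)})\otimes\id$ and $\xi,\eta\in M\oo M$,
\begin{equation}\label{product}
T_\xi T_\eta=T_{\Phi((\id\otimes\triangle)(\xi)(1\otimes\eta))}.
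\end{equation}

Let $\cA_{ij}\subset\cS$ correspond to the range of $\Pi(\triangle(P_i),M\oo P_j)$. It is invariant under left multiplication by $P_i$, right multiplication by $P_j$, and conjugation by the $r_g$. An \emph{$(i,j)$-row} is an intertwining row from $\triangle(P_i)$ to $M\oo P_j$. For a $(j,k)$-row $\eta$, put
$$p_\eta=\sum_c\eta_c(1\otimes e_k)\eta_c^*\in\triangle(P_j)'\cap(M\oo\langle M,e_k\rangle).$$
Finally, put $M_{ii}=M\ominus P_i$ and $M_{ki}=M$ for $k\neq i$. Let $\cB_{ji}$ be the closed span of $\bigcup_k\cA_{jk}M_{ki}$.

\begin{claim}\label{c1}
$\cA_{ij}\cA_{jk}\subset\cA_{ik}$.
\end{claim}

\begin{proof}
Take an $(i,j)$-row $\xi$ and a $(j,k)$-row $\eta$, and consider
$$f=\sum_a(\id\otimes\triangle)(\xi_a)\,(1\otimes p_\eta)\,(\id\otimes\triangle)(\xi_a)^*\in M\oo M\oo\langle M,e_k\rangle.$$
Since $1\otimes p_\eta$ commutes with $(\id\otimes\triangle)(M\oo P_j)$, the element $f$ commutes with $(\id\otimes\triangle)\triangle(P_i)=(\triangle\otimes\id)\triangle(P_i)$. It has finite trace. Therefore $\Phi(f)$ commutes with $\triangle(P_i)$ and has finite trace. By the Kadison--Schwarz inequality, $\Phi(f)\geq\zeta(1\otimes e_k)\zeta^*$, where $\zeta=\Phi((\id\otimes\triangle)(\xi_a)(1\otimes\eta_c))$. So $T_{\xi_a}T_{\eta_c}=T_\zeta\in\cA_{ik}$, and Lemma \ref{rows} finishes the proof.
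\end{proof}

\begin{claim}\label{c2}
For each $j$, the span of $\bigcup_k\cA_{jk}M$ is dense in $\cS$. Moreover, $\cB_{ji}^\perp\subset\cA_{ji}$.
\end{claim}

\begin{proof}
By \eqref{dict}, the closed span corresponds to $(1-q)L^2(M\oo M)$ for a projection $q\in\triangle(P_j)'\cap M\oo M$. Then $q\,\Pi(\triangle(P_j),M\oo P_k)=0$ for all $k$, so $q=0$ by (1).

It follows that $\cA_{ji}+\cB_{ji}$ is dense. The projections onto $\cA_{ji}$ and $\cB_{ji}$ both belong to $\triangle(P_j)'\cap(M\oo\langle M,e_i\rangle)$, and the first is central there. So they commute, which gives the inclusion.
\end{proof}

The next claim is where \eqref{sep} is used.

\begin{claim}\label{c3}
Let $K$ be a strongly compact group of unitaries of $H$ which commutes with $P_j$ and is normalized by every $r_g$. Then $u^*\cA_{ij}^*\perp\cB_{ji}$ for all $u\in K$.
\end{claim}

\begin{proof}
Define a normal representation $\pi$ of $M\oo M$ on $\cS$ by $\pi(z)T_\zeta^*=T_{\zeta z^*}^*$. By \eqref{dict}, $\pi(v_g\otimes y)T=yr_g^*Tr_g$. In particular, $\pi$ commutes with right multiplication by $M$.

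Take an $(i,j)$-row $\xi$, with homomorphism $\theta$, and a $(j,k)$-row $\eta$. The formula $C_a(m)=T_{\xi_a}^*m$ defines a bounded right $M$-modular operator $C_a:L^2(M)\to\cS$, because $\|T_{\xi_a}^*m\|_2=\|\triangle(m^*)\xi_a\|_2\leq\|\xi_a\|\|m\|_2$. The relation $\triangle(x)\xi=\xi\theta(x)$ becomes
\begin{equation}\label{column}
C_ax=\sum_b\pi(\theta(x)_{ab})C_b\quad\text{for }x\in P_i.
\end{equation}

View $p_\eta$ as an operator on $\cS$. It commutes with left multiplication by $P_j$, right multiplication by $P_k$, and conjugation by the $r_g$. Let $K$ act on $\cS$ by left multiplication. The Haar average $\tilde p=\int_Kup_\eta u^*\,du$ has the same three properties, so it commutes with $\pi(M\oo P_j)$. By \eqref{column},
$$D:=\sum_aC_a^*\tilde pC_a\in P_i'\cap\langle M,e_k\rangle.$$

We show that $\Tr(D)<\infty$. We have $p_\eta=\sum_{c,g}L_{c,g}L_{c,g}^*$, where $L_{c,g}:L^2(P_k)\to\cS$ is given by $L_{c,g}(y)=T_{\eta_c(v_g\otimes y)}$. Each $C_a^*uL_{c,g}$ is right $P_k$-modular. Hence
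\begin{align*}
\Tr(C_a^*up_\eta u^*C_a)&=\sum_{c,g}\|C_a^*uL_{c,g}(1)\|_2^2\\
&=\sum_{c,g,h}\big|\langle T_{\eta_c(v_g\otimes v_h^*)},u^*T_{\xi_a}^*\rangle\big|^2\leq\sum_c\|\eta_c\|^2\|\xi_a\|_2^2.
\end{align*}
The bound does not depend on $u$, so $\Tr(D)<\infty$.

By \eqref{sep}, $D$ vanishes on $M_{ik}$. By positivity and continuity in $u$, we get $p_\eta(u^*T_{\xi_a}^*m)=0$ for all $u\in K$ and $m\in M_{ik}$. Thus $u^*T_{\xi_a}^*m\perp T_{\eta_c}$, that is, $u^*T_{\xi_a}^*\perp T_{\eta_c}m^*$. Lemma \ref{rows} gives the claim.
\end{proof}

Taking $K$ trivial and using Claim \ref{c2}, we get $\cA_{ij}^*\subset\cB_{ji}^\perp\subset\cA_{ji}$ for all $i,j$. Hence
\begin{equation}\label{star}
\cA_{ij}^*=\cA_{ji}=\cB_{ji}^\perp.
\end{equation}
Let $\mathcal H=H\otimes\ell^2(I)$, and let $P=\bigoplus_iP_i$ act diagonally on $\mathcal H$. Let $\cA$ be the space of Hilbert--Schmidt operators on $\mathcal H$ whose $(i,j)$ entry lies in $\cA_{ij}$. It is a $*$-algebra by Claim \ref{c1} and \eqref{star}, and it is non-degenerate by Claim \ref{c2}. Since it consists of compact operators, $\cA'$ is a product of matrix algebras. So the unitary group of $\cA'$ is compact, and it is normalized by the $r_g\otimes1$.

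As $P\cA\subset\cA$, we have $\cA'\subset P'$. In particular, elements of $\cA'$ are diagonal. Apply Claim \ref{c3} to the images of the unitary group of $\cA'$ in the various coordinates. With \eqref{star}, this gives $u\cA\subset\cA$ for every unitary $u\in\cA'$. Hence $\cA'\subset\cA''$, so $\cA'$ is atomic abelian.

Let $(z_y)_{y\in Y}$ be the minimal projections of $\cA'$, and write the range of $z_y$ as $V_y=\bigoplus_iV_{y,i}$. Then $\cA''=\bigoplus_y\mathbb B(V_y)$. Since $\cA$ is closed in the Hilbert--Schmidt norm, Kaplansky's theorem shows that it is an ideal of $\cA''$. So it contains every rank one operator on $V_y$.

Fix $y$, and choose $j$ and a unit vector $\zeta\in V_{y,j}$. For $\xi\in H$, let $R_\xi=\langle\,\cdot\,,\xi\rangle\zeta$. If $\xi\in V_{y,i}$, then $R_\xi\in\cA_{ji}$. If $\xi\in M_{ik}V_{y,k}$, then $R_\xi\in\cB_{ji}$. If $\xi$ is orthogonal to every $MV_{y,k}$, then $R_\xi$ is orthogonal to every $\cA_{jk}M$. So \eqref{star} and Claim \ref{c2} yield
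\begin{equation}\label{induced}
M_{ik}V_{y,k}\perp V_{y,i}\ \text{ for all }i,k,\qquad\overline{\operatorname{span}}\bigcup_kMV_{y,k}=H.
\end{equation}

Decompose each left $P_i$-module $V_{y,i}$ into modules of the form $L^2(P_i)q$, with $q\in P_i$ a projection. Let $w_n\in V_{y,i_n}$ be the vectors corresponding to these projections $q_n$. By \eqref{induced}, for every $m\in M$, the number $\langle mw_n,w_l\rangle$ equals $\tau(mq_n)$ if $n=l$, and $0$ otherwise. So the $w_n$ are partial isometries in $M$, with $w_nw_n^*=q_n$ and with orthogonal right supports. The second part of \eqref{induced} gives $\sum_nw_n^*w_n=1$.

Let $J$ be the canonical conjugation, acting on each coordinate of $\mathcal H$. Then $N=JP'J$, and $d_y:=Jz_yJ$ is given by \eqref{form}. The $d_y$ sum to $1$ and are permuted by conjugation by the $v_h$. This makes $Y$ a $\La$-set. By \eqref{form}, $\Tr(d_yv_h)=\tau(v_h)$.

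It remains to show that $M$ and the $d_y$ generate $N$. Indeed, the $d_yv_h$ will then form an orthonormal basis of $L^2(N)$, which gives (2). By the bicommutant theorem, we must show that an operator $x$ commuting with all $r_g\otimes1$ and all $z_y$ lies in $P$. Its entries $x_{ik}$ belong to $M$. After subtracting $(E_{P_i}(x_{ii}))_i\in P$, we may assume that $x_{ik}\in M_{ik}$. Then $x_{ik}V_{y,k}$ is both contained in and orthogonal to $V_{y,i}$, for every $y$. Hence $x=0$. \qed

\section{Identification of Vertex and Edge Groups}\label{ident}

Let $\G$ act without inversions on a countable tree $(V,E)$. Fix an invariant orientation, and denote the ends of an edge $e$ by $e^+,e^-$. Assume that $M=L(\G)=L(\La)$, and let $\triangle$ be the comultiplication of $\La$. Let $G=\G\times\G$ act on the tree through the second coordinate. Thus $\cM:=M\oo M=L(G)$ and $L(G_x)=M\oo L(\G_x)$.

The first proposition is an application of Popa's malleability and spectral gap arguments \cite{Po03,Po06}. For amalgams, such arguments are carried out in \cite{IPP05,CH08}. We give a proof for general trees.

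\begin{prop}\label{vertex}
Let $\G_x$ be rigid, and put $A=\triangle(L(\G_x))$. For every non-zero projection $q\in A'\cap\cM$, there is $x'\in V$ with $Aq\prec M\oo L(\G_{x'})$.
\end{prop}

\begin{proof}
Fix $o\in V$, and let $c(g)\in\Z^{(E)}$ be the signed indicator function of the geodesic from $o$ to $go$. This is a cocycle. Put
$$\tilde\cM=L(\Z^{(E)}\rtimes G)=L^\infty([-\pi,\pi]^E)\rtimes G.$$
Define automorphisms $\alpha_t,\beta$ of $\tilde\cM$ by
$$\alpha_t(fu_g)=f(\omega)e^{it\langle c(g),\omega\rangle}u_g,\qquad\beta(fu_g)=f(-\omega)u_g.$$
Then $\alpha$ is a flow, $\beta\alpha_t=\alpha_{-t}\beta$, and $\beta$ fixes $\cM$. Writing $\xi_t(a)=\alpha_t(a)-E_\cM(\alpha_t(a))$ for $a\in\cM$, we get
\begin{equation}\label{trans}
\|\alpha_{2t}(a)-a\|_2=\|\alpha_t(a)-\beta(\alpha_t(a))\|_2\leq2\|\xi_t(a)\|_2.
\end{equation}

The $\cM$-bimodule $\mathcal K=L^2(\tilde\cM)\ominus L^2(\cM)$ is $H(X_0)$, where $X_0=\Z^{(E)}\setminus\{0\}$ carries the linear action. The bimodule $L^2(\tilde\cM)$, with the right action twisted by $\alpha_1$, is $H(X_1)$, where $X_1=\Z^{(E)}$ carries the action $k\mapsto gk-c(g)$. A stabilizer in $X_0$ preserves a finite set of edges. On the stabilizer of $k\in X_1$ we have $\|c(g)\|_1\leq2\|k\|_1$. In both cases the stabilizer has bounded orbits on the tree, so it fixes a vertex.

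Write $a_g=\triangle(u_g)$. We claim that $\alpha_t\to\id$ uniformly on $\{a_g:g\in\G_x\}$. Under (R1) this holds because the positive definite functions $g\mapsto\tau(\alpha_t(a_g)a_g^*)$ converge pointwise to $1$.

Assume (R2). The stabilizers of $\G$ on $X_0$ are amenable, so the $\cM$-bimodule $\mathcal K$ is weakly contained in $L^2(M)\otimes(L^2(M)\otimes L^2(M))$, where the second copy of $M$ acts coarsely. As a $\triangle(M)$-bimodule, the latter is a multiple of the coarse bimodule, since $\La\times\La$ acts freely on its canonical basis. Therefore the representation $(g,g')\xi=a_g\xi a_{g'}^*$ of $\G\times\G$ on $\mathcal K$ is weakly contained in the regular one. In particular, no non-amenable subgroup of $\G\times\G$ has almost invariant vectors in $\mathcal K$.

Let $H$ be as in (R2), and put $\varepsilon(t)=\sup_{h\in H}\|\alpha_t(a_h)-a_h\|_2$. If $H<\G$ has relative property (T), then $\varepsilon(t)\to0$ as before. If $C_\G(H)$ is non-amenable, there are a finite set $F\subset C_\G(H)$ and $\kappa>0$ such that, for all $h\in H$,
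$$\|\xi_t(a_h)\|_2\leq\kappa\sum_{k\in F}\|[a_k,\xi_t(a_h)]\|_2\leq2\kappa\sum_{k\in F}\|\alpha_t(a_k)-a_k\|_2.$$
So $\varepsilon(t)\to0$ by \eqref{trans}. Now let $g\in\G_x$. For every $h$ in the non-amenable group $H\cap g^{-1}Hg$, we have
$$\|a_{ghg^{-1}}\xi_t(a_g)a_h^*-\xi_t(a_g)\|_2\leq2\varepsilon(t).$$
This representation has no invariant vectors, so $\|\xi_t(a_g)\|_2\leq2\varepsilon(t)$. By \eqref{trans}, the claim follows.

Suppose that the conclusion fails for $q$. By \S\ref{sets}(a), neither $qH(X_0)$ nor $qH(X_1)$ has a non-zero $A$-central vector. Choose $t=2^{-n}$ so small that $\operatorname{Re}\tau(a_gq\,\alpha_t(a_gq)^*)\geq\tau(q)/2$ for all $g\in\G_x$. Take the element of minimal norm in the closed convex hull of the $a_gq\,\alpha_t(a_gq)^*$. Its polar part is a non-zero partial isometry $w\in q\tilde\cM\alpha_t(q)$ with $aw=w\alpha_t(a)$ for all $a\in A$.

The projection $ww^*\leq q$ commutes with $A$, so it lies in $\cM$ and is fixed by $\beta$. Hence $\alpha_t(\beta(w^*)w)$ is a non-zero partial isometry with the same properties for $2t$. After $n$ steps we obtain a non-zero $A$-central vector in $qH(X_1)$, a contradiction.
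\end{proof}

The corresponding statement for edges needs no assumption on the edge groups.

\begin{prop}\label{edge}
Assume that $V\sim Y$ for some $\La$-set $Y$. Let $e\in E$ and $A=\triangle(L(\G_e))$. For every non-zero projection $q\in A'\cap\cM$, there is $e'\in E$ with $Aq\prec M\oo L(\G_{e'})$.
\end{prop}

\begin{proof}
Let $N=\ell^\infty(V)\rtimes\G$, and define $\triangle_N$ as in the proof of Theorem \ref{criterion}. The projection
$$p=\triangle_N(\delta_{e^+}+\delta_{e^-})\in M\oo N=\ell^\infty(V)\rtimes G$$
commutes with $A$. As in \eqref{dual}, $\Tr(ap)=2\tau(a)$ for $a\in\cM$. So $p$ is a left and right bounded vector of the $\cM$-bimodule $H(V)$. The vector $p\otimes p\in H(V)\otimes_\cM H(V)$ is $A$-central, and $\|qp\otimes p\|^2=2\|qp\|_2^2=4\tau(q)$.

Identify $H(V)\otimes_\cM H(V)$ with $H(V\times V)$ by $a\delta_x\otimes\delta_{x'}b\mapsto a\delta_{(x,x')}b$. With $a_x$ as in \S\ref{sets}(c), we have $p\otimes p=\sum_{x'}\sum_xa_x^*\delta_{(x,x')}a_{x'}$. Its component on the diagonal is $\sum_xa_x^*\delta_xa_x=p$. So its off-diagonal component $\zeta$ is $A$-central and satisfies
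$$\|q\zeta\|^2=4\tau(q)-2\tau(q)>0.$$
By \S\ref{sets}(a), $Aq\prec L(G_x\cap G_{x'})$ for some $x\neq x'$. The group $G_x\cap G_{x'}$ fixes an edge.
\end{proof}

\begin{cor}\label{both}
Under the assumptions of Theorem \ref{B}(1), $V\sim Y$ for some $\La$-set $Y$. Under those of Theorem \ref{B}(2), we have $V_{\G_e}=\{e^+,e^-\}$ for every $e\in E$, and $V\sim Y$, $E\sim Z$ for some $\La$-sets $Y,Z$. In all cases the projections $d_y,d_z$ have the form \eqref{form}.
\end{cor}

\begin{proof}
By \S\ref{sets}(b), the orbit condition in Theorem \ref{B}(1) is precisely \eqref{sep} for the algebras $L(\G_x)$, with $x$ running over orbit representatives. So Proposition \ref{vertex} and Theorem \ref{criterion} give $V\sim Y$.

Now make the assumptions of Theorem \ref{B}(2). If a vertex other than $e^\pm$ had a finite $\G_e$-orbit, so would an edge other than $e$ on the geodesic joining it to $e$. Hence $V_{\G_e}=\{e^+,e^-\}$. Given $x\neq x'$, some edge $e$ at $x$ does not have $x'$ as an end, so $\G_xx'\supset\G_ex'$ is infinite. Thus $V\sim Y$. The algebras $L(\G_e)$ also satisfy \eqref{sep}, so Proposition \ref{edge} and Theorem \ref{criterion} give $E\sim Z$.
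\end{proof}

\section{Proof of Theorem \ref{A}}

Let $(V,E)$ be the Bass--Serre tree, with base edge $e$ and ends $x_1,x_2$, so that $\G_e=\Sigma$ and $\G_{x_i}=\G_i$. Condition (1) says that every edge $e'\neq e$ adjacent to $e$ has an infinite $\Sigma$-orbit. The same then holds for every $e'\neq e$, by considering the geodesic from $e$ to $e'$. In particular $vC_\G(\Sigma)\subset\Sigma$. As $\Sigma$ is icc, we get $L(\Sigma)'\cap M=\C$.

By Corollary \ref{both}, $V\sim Y$ and $E\sim Z$. Fix $z\in Z$ and put $\Om=\La_z$. Since $E$ is a single orbit and $L(\Sigma)$ is a II$_1$ factor, Remark \ref{corners} gives a unitary $u\in M$ with $d_z=u^*\delta_eu$. Conjugating the $v_h$, $d_y$ and $d_z$ by $u$, we may assume that $L(\Om)=L(\Sigma)$. Then $vC_\La(\Om)$ is trivial.

The projection $\delta_{x_i}\in\ell^\infty(Y)\rtimes\La$ has trace one and commutes with $L(\Om)$. By \S\ref{sets}(b), it equals $d_{y_i}$ for some $y_i\in Y$. Put $\La_i=\La_{y_i}$. Then
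$$L(\La_i)=\{d_{y_i}\}'\cap M=\{\delta_{x_i}\}'\cap M=L(\G_i).$$
These two algebras generate $M$, intersect in $L(\Om)$, and are free over $L(\Om)$. So $\La_1,\La_2$ generate $\La$ and intersect in $\Om$, and every alternating product of elements of $\La_1\setminus\Om$ and $\La_2\setminus\Om$ has trace zero. Hence $\La=\La_1*_\Om\La_2$. \qed

\begin{remark}
Rigidity was used only through Proposition \ref{vertex}. So under condition (1) alone, the conclusion of Theorem \ref{A} holds for a given $\La$ \emph{if and only if} the pair $L(\G_1),L(\G_2)$ satisfies Theorem \ref{criterion}(1). Some assumption on the $\G_i$ is necessary. If $\G_i=\Sigma*\Z$ with $\Sigma$ icc amenable, then $L(\G)\cong L(\F_3)$ by \cite{Dy93}, while $\F_3$ has no icc amenable subgroup.
\end{remark}

\section{Proof of Theorem \ref{B}}

By Corollary \ref{both}, it remains to turn $(Y,Z)$ into a tree, in the setting of part (2). Write $B_e=L(\G_e)$. Fix $z\in Z$, put $\Om=\La_z$, and write $d_z=\sum_nw_n^*\delta_{e_n}w_n$ as in \eqref{form}, with the $e_n$ taken from a fixed set of orbit representatives. Define
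$$p^\pm=\sum_nw_n^*\delta_{e_n^\pm}w_n\in N(V)=\ell^\infty(Y)\rtimes\La.$$
Since $\delta_{e^\pm}$ commutes with $B_e$, these are orthogonal projections. They commute with $L(\Om)$ by \eqref{corner}, and $\Tr(mp^\pm)=\tau(m)$ for $m\in M$.

\begin{claim}\label{ends}
The set $Y_\Om$ consists of two points $y,y'$, and $p^+-p^-=(d_y-d_{y'})b$ for a unitary $b\in M$.
\end{claim}

\begin{proof}
Let $p\in L(\Om)'\cap N(V)$ be a finite trace projection. Fix $n$ and put $e=e_n$. By \eqref{corner}, $p$ commutes with $w_n^*B_ew_n$. So $w_npw_n^*=p'q_n$ for a projection $p'\in B_e'\cap N(V)$ lying under the central support $s$ of $q_n$ in $B_e$.

The weight $\Tr(p'\,\cdot\,)$ is a trace on $B_e$, and it is finite on $q_n$. Hence it is finite on a sequence of central projections increasing to $s$. So $p'$ is a supremum of finite trace projections commuting with $B_e$. By \S\ref{sets}(b) and Corollary \ref{both}, $p'\leq\delta_{e^+}+\delta_{e^-}$. Summing over $n$ gives $p\leq p^++p^-$.

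Applying \S\ref{sets}(b) to $\Om$, we conclude that $1_{Y_\Om}=p^++p^-$. Taking traces gives $Y_\Om=\{y,y'\}$. By \S\ref{sets}(c), $p^\pm=d_ya^\pm+d_{y'}c^\pm$ with $a^\pm,c^\pm\in M$. The identity $\Tr(mp^\pm)=\tau(m)$ forces $a^\pm+c^\pm=1$. So the formula holds with $b=a^+-a^-$. Finally, $2\|m\|_2^2=\|(p^+-p^-)m\|_2^2=2\|bm\|_2^2$ for all $m\in M$, so $b$ is unitary.
\end{proof}

Declare $y,y'$ to be the ends of $z$. This defines a graph on which $\La$ acts.

\emph{The graph has no cycles.} For $x\in V$, let $\chi_x\in\ell^\infty(E)$ be the indicator function of the edges $e$ such that $x$ is closer to $e^+$ than to $e^-$. This family is equivariant, and $\chi_{e^+}-\chi_{e^-}=\delta_e$. Lemma \ref{transfer} gives an $M$-bimodular map $S$ with values in $N(E)$ such that $S(\delta_x)=\chi_x$. Each $d_y$ is in its domain by \eqref{form}. We have $S(p^+-p^-)=\sum_nw_n^*\delta_{e_n}w_n=d_z$, so Claim \ref{ends} gives
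$$S(d_y)-S(d_{y'})=d_zb^*.$$
Summing along a cycle with distinct edges $z_1,\dots,z_k$ would give $\sum_jd_{z_j}b_j=0$ with unitaries $b_j$. This is impossible, as the $d_{z_j}$ are non-zero and mutually orthogonal.

\emph{The graph is connected.} Let $\bar Y$ be the $\La$-set of connected components, and let $[y]$ be the component of $y$. Lemma \ref{transfer}, applied to $\La$ and $Y$, gives an $M$-bimodular map $R$ with values in $\ell^\infty(\bar Y)\rtimes\La$ such that $R(d_y)=d_{[y]}$. By \S\ref{sets}(c), each $\delta_x$ is in its domain, and the elements $a_x=R(\delta_x)$ form a $\G$-equivariant family of contractions. Substituting the expansions of the $\delta_{x_n}$ shows that
$$R\Big(\sum_nw_n^*\delta_{x_n}w_n\Big)=\sum_nw_n^*a_{x_n}w_n\quad\text{whenever }\sum_nw_n^*w_n=1.$$
By Claim \ref{ends}, $R(p^+-p^-)=0$. Hence $q_n(a_{e_n^+}-a_{e_n^-})=0$ for all $z$ and $n$.

Fix an orbit representative $e$. The element $a_{e^+}-a_{e^-}$ commutes with $B_e$, so its annihilator in $B_e$ is $B_e(1-s)$ for a central projection $s$. This $s$ is orthogonal to all the $q_n$ with $e_n=e$. Therefore, for every $z$,
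$$d_zs\delta_e=\sum_{n:\,e_n=e}w_n^*q_nE_{B_e}(w_n)s\delta_e=0.$$
As the $d_z$ sum to $1$, we get $s=0$, that is, $a_{e^+}=a_{e^-}$. By equivariance and connectedness of $(V,E)$, all $a_x$ are equal to one element $a$, which commutes with $M$. Now \eqref{form} gives $d_{[y]}=R(d_y)=a$ for every $y\in Y$. So $\bar Y$ is a single point. \qed

\section{Proofs of Corollaries \ref{C} and \ref{D}}

\subsection*{Proof of Corollary \ref{C}}
Put $P_i=L(\G_i)$ and $B=L(\Sigma)$. Since $[\G_i:\Sigma]=\infty$, Theorem \ref{B}(1) gives $V\sim Y$. The algebra $N(V)$ is a sum of two factors, and the orbits in $Y$ give a partition of unity in its center. By Remark \ref{corners}, we get (1) if there are two orbits, and (2) if there is one. In case (2) the center of $L(\Th)$ is two-dimensional, so $\La$ has torsion.

Assume now that $\La$ is torsion-free and $B'\cap M=\C$. We may suppose that $P_1=L(\Th_1)$ and $P_2=uL(\Th_2)u^*$, with $\Th_i<\La$ and $u$ unitary. For $b\in B$ we have $bu=u(u^*bu)$, with $b\in L(\Th_1)$ and $u^*bu\in L(\Th_2)$. The component $u_D$ of $u$ on a double coset $D\in\Th_1\backslash\La/\Th_2$ satisfies the same relation. So $u_Du^*$ commutes with $B$ and is a scalar. Thus $u$ is supported on a single double coset. After replacing $\Th_2$ by a conjugate, we may assume that this coset is $\Th_1\Th_2$.

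Put $\Om=\Th_1\cap\Th_2$. The map $v_hv_k\mapsto v_he_{L(\Om)}v_k$ embeds the $L(\Th_1)$-$L(\Th_2)$-bimodule $\ell^2(\Th_1\Th_2)$ into $L^2(\langle M,e_{L(\Om)}\rangle)$. The image of $u$, multiplied on the right by $u^*$, is $B$-central. So $B\prec L(\Om)$. If $h\in vC_\La(\Om)$, then $B\prec L(C_\Om(h))$, and hence $L(C_\Om(h))'\cap M\prec\C$. This relative commutant contains $L(\langle h\rangle)$, which is diffuse unless $h=1$. Therefore $L(\Om)'\cap M=\C$.

We can now exchange the roles of the two groups and conclude that $w=u^*$ is supported on a single double coset $D\in\G_1\backslash\G/\G_2$. Since $1=uw\in\ell^2(\Th_1\Th_2)w=\overline{\operatorname{span}}\,P_1wP_2\subset\ell^2(D)$, we have $D=\G_1\G_2$.

For $g\in\G_2$, put $a_g=E_{P_1}(wu_g^*)$. If $\gamma\in\G_1\setminus\Sigma$, then $\G_1\G_2\gamma\cap\G_1\G_2=\G_1$. So for $g,g'\in\G_2$,
$$\langle a_{g'}u_\gamma,a_g\rangle=\langle wu_{g'}^*u_\gamma,wu_g^*\rangle=\tau(u_gu_{g'}^*u_\gamma)=0.$$
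Thus $a_g^*a_{g'}\in B$. Let $\mathcal L\subset L^2(P_1)$ be the closed right $B$-module generated by the $a_g$. An orthonormal basis of $\mathcal L$ over $B$ then consists of partial isometries with orthogonal ranges and with right supports in $B$. As $B$ is a II$_1$ factor, these supports can be taken orthogonal. So the sum of the basis extends to a unitary $w_1\in P_1$ with $\mathcal L\subset w_1L^2(B)$.

It follows that $w_1^*a_g\in B$ for all $g\in\G_2$, that is, $w_1^*w\in P_2$. Hence $L(\Th_i)=w_1P_iw_1^*$ for both $i$. We conclude as in the last paragraph of the proof of Theorem \ref{A}. \qed

\subsection*{Proof of Corollary \ref{D}}
By Theorem \ref{A}, we may assume that $L(\La_i)=L(\G_i)$ and $L(\Om)=L(\Sigma)$. Choose unitaries $w_i\in L(\G_i)$ with $w_i\mathbb T\La_iw_i^*=\mathbb T\G_i$. Then $w_i\mathbb T\Om w_i^*=\mathbb T\Sigma_i$ for a subgroup $\Sigma_i<\G_i$.

The algebra $L(\Sigma_i)=w_iL(\Sigma)w_i^*$ is irreducible in $M$ and commutes with $w_i\delta_ew_i^*\in N(E)$. By \S\ref{sets}(b), $w_i\delta_ew_i^*=\delta_{ge}$ for some $g\in\G$. Then $u_g^*w_i\in L(\Sigma)$, which forces $g\in\G_i$. Replacing $w_i$ by $u_g^*w_i$, we may assume that $w_i\in L(\Sigma)$ and $\Sigma_i=\Sigma$.

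Now $w=w_1w_2^*\in L(\Sigma)$ normalizes $\mathbb T\Sigma$, and so induces an automorphism $\phi$ of $\Sigma$. Every $k$ in the support of $w$ has a finite orbit under $k\mapsto\phi(g)kg^{-1}$. Hence $k^{-1}k'$ has a finite conjugacy class in $\Sigma$, for any two such elements $k,k'$. So $w\in\mathbb T\Sigma$. Then $w_1\mathbb T\La_2w_1^*=w\mathbb T\G_2w^*=\mathbb T\G_2$, and therefore $w_1\mathbb T\La w_1^*=\mathbb T\G$. \qed

\section{Proof of Theorem \ref{E}}

All three examples come from one free product identity, in the spirit of \cite{Dy93,DR01}. Direct sums of two algebras are given equal weights.

\begin{lem}\label{free}
Let $Q$ be a II$_1$ factor, and let $P_1,P_2$ be copies of $\mathbb M_2(\C)\otimes Q$. Then $P_1*P_2\cong(Q\oplus Q)*L(\Z)$. Under this isomorphism, $Q\oplus Q=w_1^*P_1w_1\oplus w_2^*P_2w_2$ for partial isometries $w_k$ with $w_kw_k^*\in P_k$.
\end{lem}

\begin{proof}
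Let $N_0=\mathbb M_2(\C)*\mathbb M_2(\C)\subset P_1*P_2$. By \cite{Dy93}, both $N_0$ and $\C^2*L(\Z)$ are isomorphic to the factor $L(\F_{3/2})$. So $N_0=D*L(\Z)$, with $D=\C z_1\oplus\C z_2$ and $\tau(z_k)=1/2$. Choose $w_k\in N_0$ such that $w_k^*w_k=z_k$ and $w_kw_k^*$ is a minimal projection of the $k$-th copy of $\mathbb M_2(\C)$. The algebra $\tilde Q=w_1^*P_1w_1\oplus w_2^*P_2w_2$ is a copy of $Q\oplus Q$. Together with $N_0$, it generates $P_1*P_2$.

Consider a word $n_0x_1n_1\cdots x_rn_r$ with $r\geq1$. Here $n_j\in N_0$, with $E_D(n_j)=0$ for $0<j<r$, and $x_j=w_{k_j}^*a_jw_{k_j}$, with $a_j\in1\otimes Q\subset P_{k_j}$ of trace zero. If $k_j=k_{j+1}=k$, then $w_kn_jw_k^*$ is orthogonal to the $k$-th copy of $\mathbb M_2(\C)$. Expand the elements of $N_0$ lying between the $a_j$ into reduced words, and absorb neighboring matrices into the $a_j$. This produces only reduced words in $P_1*P_2$, so the trace is zero. Thus $\tilde Q$ and $N_0$ are free over $D$, and $P_1*P_2=\tilde Q*_D(D*L(\Z))=\tilde Q*L(\Z)$.
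\end{proof}

(1) Put $Q=L(\F_5\times\F_2)$ and $\Th=\F_5\times\F_2\times\Z/2$. Voiculescu's formula $L(\F_2)\cong\mathbb M_2(\C)\otimes L(\F_5)$ \cite{Vo90} gives $\mathbb M_2(\C)\otimes Q\cong L(\F_2\times\F_2)$. Also $Q\oplus Q=L(\Th)$ and $L(\Z)\cong L(\Z^2)$. So Lemma \ref{free} gives the isomorphism. The groups $\Th$ and $\Z^2$ are freely indecomposable and not cyclic. By Kurosh's theorem, every non-trivial free decomposition of $\La$ has a factor isomorphic to $\Z^2$.

(2) Let $\Sigma$ be an icc amenable group, and put $\G_i=(\Sigma\times\F_2)\times\F_2$ and $\La=\Sigma\times(\Th*\Z^2)$. By (1), $L(\G)=L(\La)$, with $L(\Sigma\times\Th)\prec L(\G_i)$ for both $i$. Suppose that $\La=\La_1*_\Om\La_2$ as in Theorem \ref{A}. By \S\ref{sets}(b), $\Sigma\times\Th$ has a finite orbit in both $\La/\La_1$ and $\La/\La_2$. So a finite index subgroup of it fixes an edge of the Bass--Serre tree of $\La$. This is impossible, because $\Om$ is amenable.

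(3) Let $S=\Z\wr\Z$, and let $S_1,S_2$ be copies of $S$. Put
$$G=((S\times\Z/2)*\Z)\times(S*\Z),\qquad\Sigma=(S\times\Z/2)\times S,\qquad\G=G*_\Sigma G.$$
Free factors are malnormal, so $\Sigma$ has trivial one-sided commensurator in $G$. Put also $G'=(S_1*S_2)\times(S*\Z)$ and $C_k=L(S_k\times S)$. Apply Lemma \ref{free} with $Q=L(S)\cong\mathbb M_2(\C)\otimes L(S)$. We may then identify $P:=L(G)=L(G')$ in such a way that
$$B:=L(\Sigma)=w_1^*C_1w_1\oplus w_2^*C_2w_2,\qquad q_k:=w_kw_k^*\in C_k.$$

Let $\La$ be the fundamental group of the graph of groups with two vertex groups $G'$, joined by two edges with groups $S_1\times S$ and $S_2\times S$. Then $L(\La)$ is generated by $P$, a second copy $\bar P$, and unitaries $t_1=1$ and $t_2$ with $t_k\bar ct_k^*=c$ for $c\in C_k$. The unitary $U=\sum_kw_k^*t_k\bar w_k$ satisfies $U\bar bU^*=b$ for $b\in B$.

If $x\in P\ominus B$, then $w_kxw_k^*\perp C_k$. Hence an alternating word in $P\ominus B$ and $U(\bar P\ominus\bar B)U^*$ expands into reduced words for the graph of groups, and has trace zero \cite{Se80}. So $P$ and $U\bar PU^*$ are free over $B$. The algebra they generate contains $w_kU\bar PU^*w_l^*=q_kt_k\bar Pt_l^*q_l$. As the $C_k$ are factors, it contains $t_k\bar Pt_l^*$, and so it is all of $L(\La)$. Thus $L(\La)\cong P*_BP=L(\G)$.

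Finally, $\La$ is torsion-free, while $L(\Sigma)$ has a two-dimensional center. So no subgroup $\Om<\La$ satisfies $L(\Om)\cong L(\Sigma)$. \qed

\end{document}
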